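# Dynamic stabilization of the Rayleigh–Taylor instability for the free-boundary Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1969 Wolf observed that fast vertical vibration can hold a heavy fluid on top of a light one. We prove this for the three-dimensional free-boundary Navier–Stokes equations in a horizontally periodic layer, for any cell size and any positive viscosities and surface tension. At high frequency $\omega$, the flat interface is nonlinearly exponentially stable for vibration amplitudes in a window $\omega^{-1}\lesssim A\lesssim\omega^{-1/2}$. It is nonlinearly unstable on both sides. The lower threshold is found with its exact constant, and the upper one up to a constant factor.

## 1. The problem and the results

### 1.1 Equations

Let $\Sigma=\mathbb R^2/(L_1\mathbb Z\times L_2\mathbb Z)$. Two fluids with densities $\rho_\pm>0$ and viscosities $\mu_\pm>0$ fill $\Sigma\times(-h_-,h_+)$. They are separated by the graph $x_3=\eta(x_h,t)$ of a mean-zero function, and fluid $+$ is on top.

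We also allow one layer to be a vacuum. In that case its $\rho$, $\mu$ and $p$ are zero, and its wall and the continuity condition on the velocity are dropped. Put
$$\delta=\rho_+-\rho_-\ne0,\qquad \bar\rho=\rho_++\rho_-,\qquad \bar\mu=\mu_++\mu_- .$$

The container is displaced vertically by $Af(\omega t)$, where $A,\omega>0$ and $f$ is smooth, nonconstant and $2\pi$-periodic. As in [1], we work in the frame of the container and subtract the time-dependent hydrostatic pressure. With gravity $g>0$ and surface tension $\sigma>0$, the equations are
$$
\begin{cases}
\rho(u_t+u\cdot\nabla u)-\mu\Delta u+\nabla p=0,\quad \operatorname{div}u=0&\text{in each fluid},\\
[\![u]\!]=0,\quad \eta_t=u\cdot N&\text{on the interface},\\
[\![pI-\mu\mathbb Du]\!]N=\big(\sigma\mathcal H(\eta)+(\delta g-\gamma(t))\eta\big)N&\text{on the interface},\\
u=0&\text{on the walls}.
\end{cases}\tag{1}
$$
Here $\mathbb Du=\nabla u+\nabla u^{\mathsf T}$, $N=(-\nabla\eta,1)$, $\mathcal H(\eta)=\operatorname{div}(\nabla\eta/|N|)$, and $[\![\cdot]\!]$ is the upper trace minus the lower trace. The vibration enters only through
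$$\gamma(t)=-\delta A\omega^2f''(\omega t),\qquad\text{which has period }P=2\pi/\omega .$$
We write $\xi$ for horizontal wave vectors and $k=|\xi|$. The smallest nonzero value of $k$ is $k_1=2\pi/\max(L_1,L_2)$.

### 1.2 Solutions and stability

Let $\Omega_\pm$ be the flat layers, and let $\Omega$ be the flat slab occupied by fluid. Fix $\chi\in C_c^\infty(\mathbb R)$, equal to $1$ near $0$ and supported in $|r|<k_1\min h_\pm$. Define
$$\hat\theta(\xi,x_3)=\chi(kx_3)\hat\eta(\xi),\qquad \Phi(x)=x+\theta e_3,\qquad J=1+\partial_3\theta .$$
Following Beale [3], define $v$ by $u\circ\Phi=J^{-1}(\nabla\Phi)v$, and write $p$ again for $p\circ\Phi$.

Let $\mathsf H^j$ be the space of functions whose horizontal derivatives of order at most $2$ lie in $H^j$ of each fluid layer. Let $\mathcal V$ be the space of solenoidal fields in $H^1(\Omega)$ that vanish on the walls. The phase space is
$$X=\Big\{(v,\eta)\in(\mathcal V\cap\mathsf H^1)\times H^4(\Sigma):\ \int_\Sigma\eta=0\Big\}.$$
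Solutions on a bounded time interval $I$ are taken in the Hilbert space $\mathbb E(I)$ defined by
$$v\in H^1(I;\mathsf H^0)\cap L^2(I;\mathcal V\cap\mathsf H^2),\quad p\in L^2(I;\mathsf H^1),\quad \eta\in H^1(I;H^{7/2})\cap L^2(I;H^{9/2}),$$
with $\int_\Sigma\eta=0$. For two fluids we also normalize $\int_\Omega p=0$. Elements of $\mathbb E(I)$ satisfy $(v,\eta)\in C(\bar I;X)$.

The flat state is **stable** if there are $C,\lambda>0$ such that all sufficiently small data in $X$ generate unique global solutions of (1) with
$$\|(v,\eta)(t)\|_X\le Ce^{-\lambda t}\|(v,\eta)(0)\|_X .$$
It is **unstable** if there is $\varepsilon_0>0$ such that some solutions of (1), with arbitrarily small data in $X$, reach $\|\eta(t)\|_{L^2}\ge\varepsilon_0$.

### 1.3 Results

Let $\langle\cdot\rangle$ denote the average over a period. Set
$$m_k=\frac{\rho_+\coth kh_++\rho_-\coth kh_-}{k},\qquad c_k=\sigma k^2-\delta g,$$
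$$U=A\omega\,\langle f'^2\rangle^{1/2},\qquad B=|\delta|\,\|f''\|_\infty\,A\sqrt{\frac{\omega}{\bar\rho\bar\mu}} .$$
Thus $U$ is the root-mean-square speed of the container, and $B$ compares $A$ with the thickness of the viscous boundary layer. The Rayleigh–Taylor regime is $c_{k_1}<0$. In that regime define
$$U_c=\frac{\sqrt{m_{k_1}(\delta g-\sigma k_1^2)}}{\delta}.$$

**Theorem A (dynamic stabilization).** Suppose $c_{k_1}<0$. There is a constant $B_*$, independent of $A$ and $\omega$, with the following property. For all $\varepsilon\in(0,1)$ and $\bar A>0$ there is $\omega_0$ such that, for $\omega\ge\omega_0$, the flat state is

1. unstable if $U\le(1-\varepsilon)U_c$;
2. stable if $U\ge(1+\varepsilon)U_c$ and $B\le 1/10$;
3. unstable if $B\ge B_*$ and $A\le\bar A$.

Since $B$ is a constant multiple of $U/\sqrt\omega$, every fixed speed $U>U_c$ stabilizes the interface at all sufficiently high frequencies.

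**Theorem B (obstructions at every frequency).**

1. If $c_{k_1}<0$, $f=\cos$ and $U\le U_c$, the flat state is unstable for every $\omega>0$.
2. If $\delta>0$, then for every $A$, $\omega$ and $f$ there is $\sigma_0>0$ such that the flat state is unstable for $0<\sigma<\sigma_0$.

Consequently, sinusoidal vibration with speed $U$ can stabilize the interface if and only if $U>U_c$.

**Theorem C (the Faraday problem).** Suppose $c_{k_1}\ge0$. There is $B_*$ such that, for every $\bar A>0$ and all sufficiently large $\omega$, the flat state is stable if $B\le1/10$, and unstable if $B\ge B_*$ and $A\le\bar A$.

The decay rate and the size of the basin of attraction may depend on $A$ and $\omega$. We do not decide the range $1/10<B<B_*$.

### 1.4 Previous results

*Without vibration.* Nonlinear Rayleigh–Taylor instability for viscous fluids with a sharp interface was proved by Prüss and Simonett [17]. The criterion given by the sign of $c_{k_1}$ was established, in closely related geometries, by Wang, Tice and Kim [21, 22] and by Wilke [23].

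*With vibration.* Stabilization was observed by Wolf [24], and more recently in the levitation experiments of Apffel, Novkoski, Eddi and Fort [2]. Troyon and Gruber [20] concluded from linear theory that both viscosity and surface tension are needed. Later work uses averaging, amplitude equations, approximate models and Floquet computations [13, 16, 19, 25]. See [26, 27] for recent studies of the competition with the Faraday instability. The value $U_c$ is the one predicted by formal Kapitza averaging, and we do not claim the formula as new. Averaging has been justified for vibrational convection [14].

*The Faraday problem.* The linear theory is due to Benjamin and Ursell [4] for ideal fluids and to Kumar and Tuckerman [12] for viscous ones. The best nonlinear theorem that I know for (1) is that of Altizio, Tice, Wu and Yasuda [1]. They treat one fluid lying above a plate, which is stable without vibration. They show that it remains stable when $A\omega^2+A\omega^3$ is small. Under a stronger smallness condition they also treat $\sigma=0$.

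To my knowledge, Theorem A is the first proof of dynamic stabilization for the free-boundary Navier–Stokes equations, and Theorems A(3) and C are the first proofs of nonlinear Faraday instability for them. For $\sigma>0$, Theorem C enlarges the high-frequency stable range of [1] from $A\lesssim\omega^{-3}$ to $A\lesssim\omega^{-1/2}$, and shows that the exponent $1/2$ is optimal.

### 1.5 Method

The key idea of [1] is that the vibration is a linear boundary term which viscous dissipation can absorb. Absorbing all of it would discard the stabilizing effect. We therefore absorb it only on the nonzero temporal harmonics, where the fluid's resistance is at least of order $\omega^{3/2}$, uniformly in $k$.

What remains on the zero harmonic is an effective stiffness $\kappa_k$, together with an error that dissipation again absorbs. Jensen's inequality then shows that $\kappa_k\ge c_k$ at every wavelength. Asymptotics are therefore needed for only finitely many $k$.

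## 2. The impedance of the interface

Fix $\xi\ne0$ and write $m=m_k$, $c=c_k$. Let $V$ be the space of complex profiles $u(x_3)$ such that $u(x_3)e^{i\xi\cdot x_h}$ lies in the complexification of $\mathcal V$. On profiles, $\nabla=(i\xi,\partial_3)$. Put
$$(u,\varphi)=\int\rho\,u\cdot\bar\varphi\,dx_3,\qquad a(u,\varphi)=\frac12\int\mu\,\mathbb Du:\overline{\mathbb D\varphi}\,dx_3,\qquad Tu=u_3(0).$$
Write $\|u\|_\rho^2=(u,u)$ and $a(u)=a(u,u)$. Let $H$ be the closure of $V$ in $\|\cdot\|_\rho$. Korn's inequality on $\Omega$ gives $c_K>0$, independent of $\xi$, such that
$$a(u)\ge c_K\big(k^2\|u\|_\rho^2+\|\partial_3u\|_\rho^2\big).\tag{2}$$

Let $w=u_3$, and let $u_\perp$ be the horizontal component orthogonal to $\xi$. By incompressibility the component along $\xi$ is $iw'/k$. Hence $w\in H^2$, $w=w'=0$ on the walls, and
$$\|u\|_\rho^2=\int\rho\big(|w|^2+k^{-2}|w'|^2+|u_\perp|^2\big),$$
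$$a(u)=\int\mu\big(4|w'|^2+k^{-2}|w''+k^2w|^2+k^2|u_\perp|^2+|u_\perp'|^2\big).$$

Among $H^1$ functions with $w(0)=1$ that vanish on the walls, the first integral is minimized by $w=\sinh k(h_\pm-|x_3|)/\sinh kh_\pm$. The admissible $w$ are dense in this class. Therefore
$$\inf_{Tu=1}\|u\|_\rho^2=m\ge\bar\rho/k.\tag{3}$$

Let $u_0$ minimize $a$ on $\{Tu=1\}$, and put $z=a(u_0)$. We have
$$4|w'|^2+k^{-2}|w''+k^2w|^2\ge\frac2k\Big|\big(|w'|^2+k^2|w|^2\big)'\Big| .$$
Integrating over each layer bounds $z$ from below. The test function $w=\chi(kx_3)$ bounds it from above. With (2) and (3) we obtain
$$2\bar\mu k\le z\le Ck,\qquad \|u_0\|_\rho^2\le \frac{z}{c_Kk^2},\qquad zm\ge2\bar\rho\bar\mu .\tag{4}$$

**Lemma 1.** There are numbers $0<\lambda_1\le\lambda_2\le\cdots$ and $\beta_j\ge0$, with $m+\sum\beta_j=\|u_0\|_\rho^2$, such that
$$Z(\zeta)=z+m\zeta+\sum_j\beta_j\frac{\lambda_j\zeta}{\zeta+\lambda_j}\tag{5}$$
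has the following property. For $\operatorname{Re}\zeta\ge0$ there is $u_\zeta\in V$ with $Tu_\zeta=1$, $\|u_\zeta\|_\rho\le2\|u_0\|_\rho$, and
$$\zeta(u_\zeta,\varphi)+a(u_\zeta,\varphi)=Z(\zeta)\,\overline{T\varphi}\qquad\text{for all }\varphi\in V.\tag{6}$$

*Proof.* The embedding $V\subset H$ is compact. So the closure of $\ker T$ in $H$ has an orthonormal basis $e_j\in\ker T$ with $a(e_j,\varphi)=\lambda_j(e_j,\varphi)$ for all $\varphi\in\ker T$.

Put $b_j=(u_0,e_j)$ and $\beta_j=|b_j|^2$. By (3), $m$ is the squared distance from $u_0$ to $\ker T$, so $m=\|u_0\|_\rho^2-\sum\beta_j$. Define
$$u_\zeta=u_0-\sum_j\frac{\zeta b_j}{\zeta+\lambda_j}e_j .$$
The series converges in $V$, and its $H$-norm is at most $\|u_0\|_\rho$.

Since $a(u_0,\cdot)=0$ on $\ker T$, the left side of (6) vanishes for $\varphi=e_j$, and hence on $\ker T$. For $\varphi=u_0$ it equals
$$z+\zeta\|u_0\|_\rho^2-\sum_j\frac{\beta_j\zeta^2}{\zeta+\lambda_j}=Z(\zeta).\qquad\square$$

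Define the dispersion function
$$D(\zeta)=\zeta Z(\zeta)+c .$$
It is holomorphic near the closed right half-plane, and $D(\bar\zeta)=\overline{D(\zeta)}$.

**Lemma 2.** The following hold for $\operatorname{Re}\zeta\ge0$.

* **(i)** $\operatorname{Re}Z\ge z$ and $|Z|^2\ge z^2+m^2|\zeta|^2$. For real $\tau$, $\operatorname{Re}D(i\tau)\le c-m\tau^2$.
* **(ii)** $|\zeta Z'|\le\sqrt2\,|Z|$ and $|Z-z|\le z|\zeta|/(c_Kk^2)$.
* **(iii)** $D(\zeta)/(m\zeta^2)\to1$ as $|\zeta|/k^2\to\infty$, uniformly in $\xi$.
* **(iv)** There is $\omega_1$, independent of $\xi$, such that for $|\zeta|\ge\omega_1/2$,
$$|D|\ge\tfrac12|\zeta Z|\ge\sqrt{\bar\rho\bar\mu}\,|\zeta|^{3/2},\qquad |(1/D)'|\le\frac{10}{m|\zeta|^3}.$$

*Proof.* (i) All terms of (5) lie in the same closed quadrant as $\zeta$. So the real and imaginary parts of $Z$ dominate those of $z+m\zeta$.

(ii) Use $\lambda_j\le|\zeta+\lambda_j|$. It shows that $|\zeta Z'|$ is at most the sum of the moduli of the terms of (5). This sum is at most $\sqrt2|Z|$, because the terms lie in one quadrant. The same inequality gives $|Z-z|\le|\zeta|\|u_0\|_\rho^2$, and (4) applies.

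(iii) Put $r=|\zeta|$. Since $|\zeta+\lambda_j|\ge(r+\lambda_j)/\sqrt2$,
$$|Z(\zeta)/\zeta-m|\le\sqrt2\,\big(Z(r)/r-m\big).$$
By (6), $Z(r)=\min_{Tu=1}\big(r\|u\|_\rho^2+a(u)\big)$.

For each $\epsilon>0$ there is a competitor with $\|u\|_\rho^2\le(1+\epsilon)m$ and $a(u)\le C_\epsilon k$, where $C_\epsilon$ is independent of $\xi$. For large $k$, take $w=W(kx_3)$, where $W\in C_c^\infty(\mathbb R)$ satisfies $W(0)=1$ and is close to $e^{-|x|}$ in $H^1$. For the finitely many other $k$, use (3). Hence
$$|Z(\zeta)/(m\zeta)-1|\le\sqrt2\,\epsilon+C_\epsilon' k^2/r .$$
Finally, $|c|/(mr^2)\le Ck^4/r^2$ because $k\ge k_1$.

(iv) By (i) and (4), $|Z|^2\ge2zm|\zeta|\ge4\bar\rho\bar\mu|\zeta|$.

If $c\le0$ or $c_Kk^2\le|\zeta|$, then $|c|\le|\delta|g+\sigma|\zeta|/c_K$. For large $|\zeta|$ this is at most $\frac12|\zeta Z|$, so $|D|\ge\frac12|\zeta Z|$.

Otherwise $c>0$ and, by (ii), $|\operatorname{Im}Z|\le z\le\operatorname{Re}Z$. Then
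$$|D/\zeta|\ge\operatorname{Re}(Z+c/\zeta)\ge\operatorname{Re}Z\ge|Z|/\sqrt2 .$$

In both cases,
$$|(1/D)'|\le\frac{4(1+\sqrt2)}{|\zeta|^2|Z|}\le\frac{10}{m|\zeta|^3}.\qquad\square$$

## 3. Reduction of the nonlinear problem to a scalar equation

For a $P$-periodic function $y=\sum\hat y_ne^{in\omega t}$, write $\|y\|^2=\langle|y|^2\rangle$. Put $s_n=s+in\omega$.

Call $s$, with $\operatorname{Re}s\ge0$, an **exponent** if for some $\xi\ne0$ there is a nonzero periodic $y\in L^2$ such that
$$D(s_n)\hat y_n+\widehat{(\gamma y)}_n=0\qquad\text{for all }n\in\mathbb Z.\tag{7}$$
We abbreviate (7) as $D(s+\partial_t)y+\gamma y=0$. It is the recursion used numerically in [12]. Its solutions lie in $H^2$, since $|D(\zeta)|\ge m|\zeta|^2-|c|$. The set of exponents is invariant under $s\mapsto s+i\omega$.

**Proposition 3.** If there is no exponent, the flat state is stable. If there is an exponent with $\operatorname{Re}s>0$, it is unstable.

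The rest of this section proves Proposition 3. Within it, constants may depend on $A$ and $\omega$, but not on $\xi$.

### 3.1 The linear problem

Consider
$$
\begin{cases}
\rho v_t-\mu\Delta v+\nabla p=F,\qquad v(t)\in\mathcal V,\\
\eta_t=v_3\quad\text{on }\Sigma,\\
[\![pI-\mu\mathbb Dv]\!]e_3=(\sigma\Delta\eta+(\delta g-\gamma)\eta)e_3+G\quad\text{on }\Sigma .
\end{cases}\tag{8}
$$
Let $I$ be an interval of length $P$. Set
$$\mathbb G=H^{1/4}(I;H^2(\Sigma))\cap L^2(I;H^{5/2}(\Sigma)),\qquad \mathbb F=L^2(I;\mathsf H^0)\times\mathbb G .$$

**Lemma 4.** For initial data $x_0\in X$ and $(F,G)\in\mathbb F$, problem (8) has a unique solution in $\mathbb E(I)$. Its norm is at most $C(\|x_0\|_X+\|(F,G)\|_{\mathbb F})$, with $C$ independent of the position of $I$. Uniqueness also holds on shorter intervals.

*Proof.* **Step 1: removing the tangential stress.** Suppose the upper layer contains fluid; otherwise use the mirror image of this construction. Extend $G$ to $t\in\mathbb R$ and take the Fourier transform in $(t,x_h)$. Put $r=(1+k^2+|\tau|)^{1/2}$, where $\tau$ is dual to $t$.

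Choose $\psi\in C_c^\infty([0,h_+))$ with $\psi(x)=x^2/2$ near $0$. Define $\tilde v=0$ for $x_3<0$, and for $x_3>0$ set
$$\widehat{\tilde v}_h=-\frac{\psi'(rx_3)}{\mu_+r}\hat G_h,\qquad \widehat{\tilde v}_3=\frac{\psi(rx_3)}{\mu_+r^2}\,i\xi\cdot\hat G_h .$$
Then $\tilde v(t)\in\mathcal V$, $\tilde v=0$ on $\Sigma$, and $-[\![\mu\mathbb D\tilde v]\!]e_3=(G_h,0)$.

After one time derivative, or up to two space derivatives, the $L^2(dx_3)$ norm of $\widehat{\tilde v}$ is at most $Cr^{1/2}|\hat G_h|$. So $\|(\tilde v,0,0)\|_{\mathbb E}\le C\|G\|_{\mathbb G}$. Subtracting $\tilde v$, we may assume $G_h=0$.

**Step 2: the nonzero modes.** The weak form of mode $\xi\neq0$ is
$$(v_t,\varphi)+a(v,\varphi)+(c+\gamma)\eta\,\overline{T\varphi}=(\mathsf f,\varphi),\qquad\eta'=Tv,\tag{9}$$
where $(\mathsf f,\varphi)=\int F\cdot\bar\varphi+G_3\overline{T\varphi}$.

By (3), $T$ extends to a functional on $H$ of norm at most $Ck^{1/2}$. Thus $\mathsf f\in H$ and $\|\mathsf f\|_\rho\le C(\|F\|_{L^2}+k^{1/2}|G_3|)$.

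Let $\mathcal A$ be the positive self-adjoint operator of the form $a$. Then (9) is a bounded perturbation of the system $v_t+\mathcal Av=\mathsf f$, $\eta'=0$. It therefore has a unique solution with $\eta\in H^1(I)$ and
$$v\in H^1(I;H)\cap L^2(I;\operatorname{dom}\mathcal A)\subset C(\bar I;V).$$

We need bounds that are uniform in $\xi$. Let $\mathcal R$ be the initial value of $a(v)+k^4|\eta|^2$, plus $\int_I\|\mathsf f\|_\rho^2$. Testing with $v$ and using (2) gives
$$\frac{d}{dt}\big(\|v\|_\rho^2+\sigma k^2|\eta|^2\big)+a(v)\le Ck^{-2}\|\mathsf f\|_\rho^2+Ck^{1/2}|\eta|\,\|v\|_\rho .$$
By Gronwall's inequality and $|Tv|^2\le a(v)/z$,
$$\sup_I\big(k^2\|v\|_\rho^2+k^4|\eta|^2\big)+\int_I\big(k^2a(v)+k^3|\eta'|^2\big)\le C\mathcal R.\tag{10}$$

Next test with $\eta u_0$ and use (4):
$$\sigma k^2|\eta|^2+\frac d{dt}\operatorname{Re}(v,\eta u_0)\le C\Big(k^{-1/2}\|v\|_\rho|\eta'|+\big(k^{1/2}a(v)^{1/2}+k^{-1/2}\|\mathsf f\|_\rho\big)|\eta|+|\eta|^2\Big).$$
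Multiply by $k^3$, integrate, and use (10) and Young's inequality. This gives $\int_Ik^5|\eta|^2\le C\mathcal R$.

The term containing $\eta$ in (9) has $H$-norm at most $Ck^{5/2}|\eta|$. So testing with $v_t$ gives $\int_I\|v_t\|_\rho^2\le C\mathcal R$.

**Step 3: pressure and vertical derivatives.** Put $h=F-\rho v_t$ and $b=G_3-(c+\gamma)\eta$. On $H^1$ profiles that vanish on the walls, consider the functional
$$\varphi\mapsto a(v,\varphi)-\int h\cdot\bar\varphi-b\,\overline{\varphi_3(0)} .$$
It vanishes on $V$.

The divergence has a bounded right inverse from mean-zero $L^2(\Omega)$ to $H_0^1(\Omega)$. Projecting it onto mode $\xi$ gives a right inverse bounded uniformly in $\xi$. Hence the functional equals $\int p\,\overline{\operatorname{div}\varphi}$ for a unique $p\in L^2$, and
$$k\|p\|_{L^2}\le C\big(k\,a(v)^{1/2}+\|h\|_{L^2}+k^{1/2}|b|\big).$$

In each layer $\nabla p-\mu\Delta v=h$. The remaining derivatives are bounded, in this order, by the identities
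$$\partial_3^2v_3=-i\xi\cdot\partial_3v_h,\qquad\partial_3p=h_3+\mu\Delta v_3,\qquad\mu\partial_3^2v_h=\mu k^2v_h+i\xi p-(h_1,h_2).$$
Integration by parts then yields the stress condition.

**Step 4: summation.** For $\xi=0$ we have $v_3=\eta=0$. The field $v_h$ solves the one-dimensional heat equation associated with the form $\int\mu|\partial_3v_h|^2$. The pressure is determined by $\partial_3p=F_3$, $[\![p]\!]=G_3$ and the normalization.

Multiplying the squared estimates by $(1+k^2)^2$ and summing over $\xi$ proves the bound. Uniqueness holds mode by mode, on any interval. $\square$

### 3.2 The nonlinear terms

The transformation of §1.2 gives $(\operatorname{div}u)\circ\Phi=J^{-1}\operatorname{div}v$. On $\Sigma$ we have $\partial_3\theta=\partial_3^2\theta=0$. It follows that $u\cdot N=v_3$, and that $[\![u]\!]=0$ is equivalent to $[\![v]\!]=0$. Thus (1) takes the form (8) with $(F,G)=\mathcal N(W)$, where $W=(v,p,\eta)$.

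**Lemma 5.** We have $\mathcal N(0)=0$, and on a small ball of $\mathbb E(I)$,
$$\|\mathcal N(W_1)-\mathcal N(W_2)\|_{\mathbb F}\le C(\|W_1\|_{\mathbb E}+\|W_2\|_{\mathbb E})\|W_1-W_2\|_{\mathbb E}.$$

*Proof.* The change of variables replaces $\nabla$ by $(\nabla\Phi)^{-\mathsf T}\nabla$ and $\partial_t$ by $\partial_t-J^{-1}\theta_t\partial_3$. So $F$ is a finite sum of terms, each an analytic function of $\nabla\theta$ times a component of one of
$$\nabla\theta\,v_t,\quad\nabla\theta\,\nabla^2v,\quad\nabla\theta\,\nabla p,\quad\nabla^2\theta\,\nabla v,\quad\nabla^3\theta\,v,\quad(\nabla^2\theta)^2v,$$
$$\nabla\theta_t\,v,\quad\theta_t\nabla v,\quad\theta_t\nabla^2\theta\,v,\quad v\nabla v,\quad\nabla^2\theta\,v\,v .$$

The space $\mathsf W=L^\infty_{x_3}H^2(\Sigma)$ is a Banach algebra. It acts boundedly on $\mathsf H^0$ by multiplication, and $\mathsf H^1\subset\mathsf W\subset\mathsf H^0$. The extension $\eta\mapsto\theta$ gains half a derivative in $L^2(\Omega)$. Hence $\|W\|_{\mathbb E}$ controls

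* $\nabla\theta$, $\nabla^2\theta$ and $v$ in $L^\infty(I;\mathsf W)$;
* $\theta_t$ in $L^2(I;\mathsf W)$, and $\nabla v$ in $L^\infty(I;\mathsf H^0)$;
* $v_t$, $\nabla^2v$, $\nabla p$, $\nabla^3\theta$ and $\nabla\theta_t$ in $L^2(I;\mathsf H^0)$.

Every listed monomial is therefore a bounded multilinear map into $L^2(I;\mathsf H^0)$.

For the boundary terms, put $\Xi=\mu(\mathbb Du)\circ\Phi$. Taking tangential and normal components of the stress condition gives
$$G_i=(e_i+\partial_i\eta\,e_3)\cdot[\![\Xi]\!]N-[\![\mu\mathbb Dv]\!]_{i3}\qquad(i=1,2),$$
$$G_3=|N|^{-2}N\cdot[\![\Xi]\!]N-[\![\mu\mathbb Dv]\!]_{33}+\sigma(\mathcal H(\eta)-\Delta\eta).$$
So $G$ is a sum of analytic functions of $\nabla\eta$ times components of $\nabla\eta\,\nabla v_\pm$, $v\,\nabla^2\eta$ or $\nabla\eta\,\nabla^2\eta$.

Let $\mathbb A=H^{3/4}(I;H^2)\cap L^\infty(I;H^{5/2})$. This is a Banach algebra that acts boundedly on $\mathbb G$. Indeed, $H^2(\Sigma)$ and $H^{5/2}(\Sigma)$ are algebras, and in one variable $H^{3/4}\cdot H^r\subset H^r$ for $0\le r\le3/4$. The vector-valued form of the last fact follows from the scalar one by taking norms inside the Fourier convolution.

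The parabolic trace theorem [15, Ch. 4], applied to horizontal derivatives of $v$, bounds $v|_\Sigma$ in $\mathbb A$ and $\nabla v_\pm|_\Sigma$ in $\mathbb G$. Also
$$\nabla\eta\in H^1(I;H^{5/2})\subset\mathbb A,\qquad \nabla^2\eta\in H^1(I;H^{3/2})\cap L^2(I;H^{5/2})\subset\mathbb G .$$

Thus $\mathcal N$ is a convergent power series near $0$ whose terms all have degree at least two. The estimate follows. $\square$

By Lemmas 4 and 5 and the contraction principle, small data $x\in X$ generate a solution $W\in\mathbb E(0,P)$ of (1). It differs from the linear solution by $O(\|x\|_X^2)$. We may take the contraction constant to be $1/2$.

This solution is unique in $\mathbb E$. Suppose another solution $\tilde W$ agrees with it up to time $t_0\in[0,P)$. For small $e>0$, reflect $(\tilde W-W)|_{(t_0,t_0+e)}$ evenly about $t_0+e$ and extend by zero. The result $W^e\in\mathbb E(0,P)$ has norm $\sqrt2\|\tilde W-W\|_{\mathbb E(t_0,t_0+e)}$, which tends to zero with $e$. The map $\mathcal N$ is local in time. So linear uniqueness and the contraction estimate, applied to $W+W^e$ and $W$, give
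$$\|\tilde W-W\|_{\mathbb E(t_0,t_0+e)}\le\tfrac12\|W^e\|_{\mathbb E}.$$
Hence $\tilde W=W$ up to time $t_0+e$.

The nonlinear period map $\Pi$ is therefore defined near $0\in X$. If $\mathcal M$ is the period map of (8) with $F=G=0$, then
$$\Pi(x)=\mathcal Mx+O(\|x\|_X^2).\tag{11}$$

### 3.3 Proof of Proposition 3

**The operator $\mathcal M$ is compact.** Apply Lemma 4 starting from each $t\in(0,P)$, and integrate in $t$. For the linear solution with data $x$ this gives $\|\mathcal Mx\|_X\le C\|(v,\eta)\|_{L^2(0,P;X)}$. The map $x\mapsto(v,\eta)\in L^2(0,P;X)$ is compact by the Aubin–Lions lemma.

**For $\operatorname{Re}s\ge0$, $e^{sP}$ is an eigenvalue of $\mathcal M$ if and only if $s$ is an exponent.** An eigenvector has a nonzero horizontal Fourier component. That component generates a solution $e^{st}(w(t),y(t))$ with $w,y$ periodic. If $y\equiv0$, the kinetic energy decreases strictly, which is impossible. So $y\not\equiv0$, and in particular $\xi\ne0$.

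By (9),
$$s_n(\hat w_n,\varphi)+a(\hat w_n,\varphi)=-\big(c\hat y_n+\widehat{(\gamma y)}_n\big)\overline{T\varphi},\qquad T\hat w_n=s_n\hat y_n .$$
The difference $d=\hat w_n-s_n\hat y_nu_{s_n}$ lies in $\ker T$. By (6) it satisfies $s_n\|d\|_\rho^2+a(d)=0$, so $d=0$. Then (6) gives (7).

Conversely, let $y\in H^2$ solve (7), and set $\hat w_n=s_n\hat y_nu_{s_n}$. For fixed $\xi$, the norm $\|u_\zeta\|_\rho$ is bounded and $a(u_\zeta)\le|Z(\zeta)|=O(1+|\zeta|)$. So $w$ is $H^1$ in time with values in $H$, and $L^2$ in time with values in $V$. The pair $e^{st}(w,y)$ solves (9) with $\mathsf f=0$. The equation then places it in the class of Step 2, and its initial value is an eigenvector.

**Stability.** If there is no exponent, compactness shows that $\mathcal M$ has spectral radius less than $1$. In an equivalent norm, $\|\mathcal M\|<1$. By (11), the iterates of $\Pi$ on small data decay geometrically. The local estimate covers the intermediate times.

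**Instability.** We use the standard argument, as in [9, 10]. If an exponent has positive real part, $\mathcal M$ has spectral radius $r>1$. Choose an eigenvalue $\lambda$ with $|\lambda|=r$ and a unit eigenvector $e$. The interface $\eta^e$ of the corresponding linear solution is not identically zero. After changing the phase of $e$, we have $\operatorname{Re}\eta^e(t_1)\ne0$ for some $t_1\in[0,P]$.

For an integer $L$ and small $\epsilon>0$, put $x_0=\epsilon\operatorname{Re}(\lambda^{-L}e)$ and $x_{n+1}=\Pi(x_n)$. Suppose $n\le L$ and $\|x_j\|\le2\epsilon r^{j-L}$ for all $j<n$. Since $\|\mathcal M^j\|\le Cr^{3j/2}$, (11) gives
$$\|x_n-\mathcal M^nx_0\|\le C\epsilon^2\sum_{j<n}r^{3(n-1-j)/2}\,r^{2(j-L)}\le C'\epsilon^2r^{2(n-L)} .$$
For $\epsilon$ small, independently of $L$, this closes the induction up to $n=L$. Hence
$$\eta(LP+t_1)=\epsilon\operatorname{Re}\eta^e(t_1)+O(\epsilon^2).$$
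Fix a small $\epsilon$ and let $L\to\infty$. Then $x_0\to0$, while $\|\eta(LP+t_1)\|_{L^2}$ stays bounded below. $\square$

## 4. Stability

Throughout this section assume $\omega\ge\omega_1$ and $B\le1/10$. Note that
$$\|\gamma\|_\infty=B\sqrt{\bar\rho\bar\mu}\;\omega^{3/2}.$$
It suffices to look for exponents in $S=\{\operatorname{Re}s\ge0,\ |\operatorname{Im}s|\le\omega/2\}$. Fix $\xi\ne0$.

### 4.1 Absorbing the nonzero harmonics

For $s\in S$, let $E_s$ be the Fourier multiplier with symbol $1/D(s_n)$ for $n\ne0$, and $0$ for $n=0$. For $n\neq0$, the segment from $in\omega$ to $s_n$ lies in $\{|\zeta|\ge\omega/2\}$. So Lemma 2(iv) gives
$$\|E_s\|\,\|\gamma\|_\infty\le2^{3/2}B<\frac27,\qquad\|E_s-E_0\|\le\frac{80|s|}{m\omega^3}.$$
Thus $I+E_s\gamma$ is invertible on $L^2$, with inverse of norm at most $7/5$. Define
$$Y_s=(I+E_s\gamma)^{-1}1,\qquad R(s)=\langle\gamma Y_s\rangle,\qquad\kappa_k=c+R(0).$$
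Both $Y_0$ and $\kappa_k$ are real.

**Lemma 6.** If $\kappa_k>0$, the mode $\xi$ produces no exponent.

*Proof.* The equations (7) with $n\ne0$ say that $(I+E_s\gamma)y=\hat y_0$, that is, $y=\hat y_0Y_s$. For a nonzero solution, the equation with $n=0$ then reads
$$sZ(s)+\kappa_k+R(s)-R(0)=0.\tag{12}$$

We have $Y_s-Y_0=-(I+E_s\gamma)^{-1}(E_s-E_0)\gamma Y_0$. Using $\bar\rho\bar\mu/m\le z/2$ from (4), we get
$$|R(s)-R(0)|\le\Big(\frac75\Big)^2\,\frac{80B^2\bar\rho\bar\mu}{m}\,|s|\le\frac45\,z|s| .$$

Equation (12) fails at $s=0$, since $\kappa_k>0$. For $s\ne0$, divide its left side by $s$. The real part of the result is at least
$$z+\kappa_k\operatorname{Re}(1/s)-\tfrac45z>0 .\qquad\square$$

### 4.2 Vibration stiffens every wavelength

**Lemma 7.** The function $Y=Y_0$ is positive, and
$$\kappa_k\,\langle1/Y\rangle\ge c+m\,\big\langle(Y'/Y)^2\big\rangle.\tag{13}$$

*Proof.* We have $Y-1=-E_0(\gamma Y)$, so $\langle Y\rangle=1$ and $Y\in H^2$. By Lemma 2(iv) and the Cauchy–Schwarz inequality,
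$$\|Y-1\|_\infty\le\sum_{n\ne0}\frac{|\widehat{(\gamma Y)}_n|}{|D(in\omega)|}\le B\Big(\sum_{n\ne0}|n|^{-3}\Big)^{1/2}\|Y\|<\frac14.\tag{14}$$
So $Y>0$.

By construction, $D(\partial_t)Y+\gamma Y=\kappa_k$. Insert (5) and use
$$\frac{\zeta^2}{\zeta+\lambda}=\zeta+\lambda\Big(\frac{\lambda}{\zeta+\lambda}-1\Big).$$
The equation becomes
$$\kappa_k=(c+\gamma)Y+zY'+mY''+\sum_j\beta_j\lambda_j\big(Y'+\lambda_j(K_jY-Y)\big),$$
where
$$K_jY(t)=\int_0^\infty\lambda_je^{-\lambda_jr}\,Y(t-r)\,dr .$$
The series converges in $L^2$, because its $j$-th term has norm at most $\beta_j\|Y''\|$.

Divide by $Y$ and average. We have $\langle\gamma\rangle=\langle Y'/Y\rangle=0$ and $\langle Y''/Y\rangle=\langle(Y'/Y)^2\rangle$. For every $r$, Jensen's inequality and periodicity give
$$\Big\langle\frac{Y(\cdot-r)}{Y}\Big\rangle\ge\exp\big\langle\log Y(\cdot-r)-\log Y\big\rangle=1 .$$
Hence $\langle K_jY/Y\rangle\ge1$, and each term of the series contributes a nonnegative amount. $\square$

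Dividing by a positive solution is a device familiar from principal eigenvalue theory [7, 11]. Formula (5) is what makes it available here.

### 4.3 Proof of stability in Theorems A and C

The function $Y$ is nonconstant, since $\gamma$ is. So (13) gives $\kappa_k>0$ whenever $c_k\ge0$. With Lemma 6 and Proposition 3, this proves the stability statement of Theorem C.

For Theorem A(2), it remains to treat the finitely many $k$ with $c_k<0$. Fix one of them and let $\omega\to\infty$. All errors below are uniform in $A$, subject to $B\le1/10$.

Using $|D(in\omega)|\ge mn^2\omega^2/2$ in (14) gives $\|Y-1\|_\infty=O(\omega^{-1/2})$. By Lemma 2(iii), uniformly in $n\ne0$,
$$m\,\widehat{(Y')}_n=-(1+o(1))\,\frac{\widehat{(\gamma Y)}_n}{in\omega}.$$

Write $\gamma=\Gamma'$, where
$$\Gamma(t)=-\delta A\omega f'(\omega t),\qquad\langle\Gamma\rangle=0,\qquad\|\Gamma\|=|\delta|U .$$
The ratio $\|\gamma\|_\infty/\omega$ is a fixed multiple of $\|\Gamma\|$. Therefore
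$$m\|Y'\|\ge(1-o(1))\Big(\|\Gamma\|-\frac{\|\gamma\|_\infty}{\omega}\|Y-1\|\Big)=(1-o(1))\,\delta U .$$
By (13),
$$m_k\kappa_k\langle1/Y\rangle\ge(1-o(1))\,\delta^2U^2-m_k|c_k| .$$

Both $m_k$ and $|c_k|$ decrease in $k$ as long as $c_k<0$. Hence $m_k|c_k|\le\delta^2U_c^2$. If $U\ge(1+\varepsilon)U_c$ and $\omega$ is large, it follows that $\kappa_k>0$ for every $k$. Lemma 6 and Proposition 3 now give Theorem A(2). $\square$

## 5. Instability below the threshold

We use the following facts about Fredholm determinants [18, Ch. 3]. For trace-class $K$, $\det(I+K)$ vanishes exactly when $I+K$ has a nontrivial kernel. The determinant is Lipschitz on bounded sets in the trace norm, and it is holomorphic along holomorphic families.

**Lemma 8.** Let $A$ and $\omega$ be arbitrary, and fix $\xi\neq0$ with $c<0$. Suppose that for every $\vartheta\in[0,1]$ the equation
$$D(\partial_t)y+\vartheta\gamma y=0\tag{15}$$
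has no nonzero real periodic solution. Then there is a real exponent $s>0$.

*Proof.* For real $s\ge0$, let $Q_s$ be the multiplier with symbol $1$ at $n=0$ and $1/(s_nZ(s_n))$ for $n\neq0$. Then
$$Q_s\big(D(s+\partial_t)+\vartheta\gamma\big)=I+K,\qquad Ky=Q_s\big((c+\vartheta\gamma)y\big)+(sZ(s)-1)\langle y\rangle .$$
Since $|s_nZ(s_n)|\ge m|s_n|^2$, the operator $K$ is trace class and depends continuously on $(s,\vartheta)$ in trace norm. It preserves real functions. So $d(s,\vartheta)=\det(I+K)$ is real and continuous, and
$$d(s,0)=D(s)\prod_{n\ge1}\Big|\frac{D(s_n)}{s_nZ(s_n)}\Big|^2 .$$

By hypothesis, $d(0,\vartheta)\ne0$ for all $\vartheta\in[0,1]$. Since $D(0)=c<0$, we get $d(0,1)<0$.

If $ms^2>|c|+\|\gamma\|_\infty$, then $D(s)>0$ and $\inf_n|D(s_n)|>\|\gamma\|_\infty$. So $d(s,\vartheta)\ne0$ for all $\vartheta$, and $d(s,1)>0$.

Hence $d(\cdot,1)$ has a positive zero, which is an exponent. $\square$

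Let $y$ be a real solution of (15), with $c<0$. Multiply by $y$, average, and use Lemma 2(i). This gives
$$m\|y'\|^2+|c|\,\|y\|^2\le|\langle\gamma y^2\rangle|.\tag{16}$$
In each of the next three proofs we show that $y=0$. Lemma 8 and Proposition 3 then give instability.

**Proof of Theorem A(1).** Take $k=k_1$. Since $\|y-\hat y_0\|\le\|y'\|/\omega$,
$$|\langle\gamma y^2\rangle|=2|\langle\Gamma yy'\rangle|\le2\delta U\|y\|\|y'\|+2\delta A\|f'\|_\infty\|y'\|^2 .$$
Thus (16) forces $y=0$ whenever
$$\delta^2U^2<|c|\,\big(m-2\delta A\|f'\|_\infty\big).$$
If $U\le(1-\varepsilon)U_c$, then $A=O(1/\omega)$, and this condition holds for large $\omega$. $\square$

**Proof of Theorem B(1).** Take $k=k_1$. If $y$ is constant, (16) gives $y=0$. If it is not, then $|\hat y_{-n}|=|\hat y_n|$ gives
$$|\langle y^2\cos\omega t\rangle|\le2\sum_{n\ge1}|\hat y_n||\hat y_{n-1}|\le2\Big(\sum_{n\ge1}n^2|\hat y_n|^2\Big)^{1/2}\Big(\sum_{n\ge1}\frac{|\hat y_{n-1}|^2}{n^2}\Big)^{1/2}<\frac{\sqrt2}{\omega}\|y'\|\|y\| .$$
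Here $U=A\omega/\sqrt2$ and $\delta U\le\sqrt{m|c|}$. Therefore
$$|\langle\gamma y^2\rangle|<2\delta U\|y'\|\|y\|\le m\|y'\|^2+|c|\|y\|^2,$$
which contradicts (16). $\square$

**Proof of Theorem B(2).** Suppose $\sigma k^2\le\delta g/2$, so that $c\le-\delta g/2$. For $n\ne0$ we have $|\operatorname{Im}D(in\omega)|\ge\omega z\ge2\bar\mu k\omega$. The nonzero harmonics and the zero harmonic of (15) give, respectively,
$$\|y-\hat y_0\|\le\frac{\|\gamma\|_\infty}{2\bar\mu k\omega}\|y\|,\qquad|\hat y_0|\le\frac{2\|\gamma\|_\infty}{\delta g}\|y-\hat y_0\| .$$
These force $y=0$ once $k$ exceeds a bound that does not depend on $\sigma$. Fix such a $k$ and put $\sigma_0=\delta g/(2k^2)$. $\square$

## 6. Faraday instability

Here $\delta$ and $c_{k_1}$ may have either sign. Put $\phi=-\operatorname{sgn}(\delta)f''$. This function has mean zero and is not identically zero, so it is negative somewhere. Let $\mathcal D(q)$ be the trace of the period matrix of Hill's equation
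$$y''+q\,\phi(\tau)\,y=0 .\tag{17}$$
The multipliers of (17) are the roots of $\lambda^2-\mathcal D(q)\lambda+1=0$.

We use two classical facts about an entire function $\Psi$ of exponential type.

* **Duffin–Schaeffer** ([8]; see also [6, Ch. 10]). Suppose the type is less than $\pi/d$, and $\Psi$ is bounded on a real sequence $(x_n)_{n\in\mathbb Z}$ with $|x_n-nd|\le d/4$. Then $\Psi$ is bounded on $\mathbb R$.
* **Phragmén–Lindelöf** [6, Ch. 6]. If $\Psi$ is bounded on $\mathbb R$, it is bounded on $\mathbb R+i$.

**Lemma 9.** For every $\alpha>0$ there is $k\in k_1\mathbb N$, $k>0$, with $|\mathcal D(\alpha/m_k)|>2$.

*Proof.* Suppose not. The function $\Psi(\zeta)=\mathcal D(\zeta^2)$ is even and entire. It has exponential type, by Gronwall's inequality applied to $|\zeta||y|+|y'|$.

Since $1/m_k=k/\bar\rho+o(1)$, the numbers $(\alpha/m_{jk_1})^{1/2}$ tend to infinity with gaps tending to zero. So for any $d>0$ and all large $|n|$, one of these numbers or its negative lies within $d/4$ of $nd$. For the finitely many other $n$, take $x_n=nd$. The two facts above show that $\Psi$ is bounded on $\mathbb R+i$.

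Take $q=(x+i)^2$ and let $x\to+\infty$. The multipliers $\lambda^{\pm1}$ stay bounded. Choose $\tau_0$, $l\in(0,1)$ and $\phi_0>0$ such that $\phi\le-\phi_0$ on $[\tau_0-l,\tau_0+l]$.

Let $y$ solve (17) with $y(\tau+2\pi)=\lambda y(\tau)$, normalized so that $\max|y|=1$ on $I_0=[\tau_0,\tau_0+2\pi]$. Then $|y'(\tau_0)|\le Cx^2$. On $[\tau_0-l,\tau_0+l]$ we have $|y|\le C$ and, for large $x$,
$$(|y|^2)''=2|y'|^2-2(x^2-1)\phi|y|^2\ge\phi_0x^2|y|^2 .$$
By the maximum principle, $|y(\tau_0)|^2\le C/\cosh(\sqrt{\phi_0}\,lx)$, which is exponentially small.

Multiply the identity $(\bar yy')'=|y'|^2-q\phi|y|^2$ by $\bar q$, take imaginary parts, and integrate over $I_0$. This gives
$$2x\int_{I_0}|y'|^2\le|q|\,\big||\lambda|^2-1\big|\,|y(\tau_0)|\,|y'(\tau_0)|\longrightarrow0 .$$
Hence $\max_{I_0}|y|\to0$, which contradicts the normalization. $\square$

**Lemma 10.** Suppose $q_*>0$ and $|\mathcal D(q_*)|>2$. There is $\epsilon_*>0$, independent of $A$, $\omega$ and $\xi$, such that the conditions
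$$\Big|\frac{|\delta|A}{m_k}-q_*\Big|<\epsilon_*,\qquad\frac{k^2}{\omega}<\epsilon_*\tag{18}$$
imply that there is an exponent with positive real part.

*Proof.* Let $L_\nu^0$ be the multiplier with symbol $(\nu+in)^{-2}$, acting on $2\pi$-periodic functions. The function $\det(I+q_*L^0_\nu\phi)$ is holomorphic for $\operatorname{Re}\nu>0$. It vanishes exactly when $e^{2\pi\nu}$ is a multiplier of (17) with $q=q_*$.

Since $|\mathcal D(q_*)|>2$, it has an isolated zero $\nu_*$ in this half-plane. Fix a small closed disc about $\nu_*$, contained in the half-plane, with no other zero.

Now put $\tau=\omega t$, $s=\omega\nu$ and $q=|\delta|A/m$. Equation (7) becomes
$$(I+qL_\nu\phi)y=0,\qquad\text{where }L_\nu\text{ has symbol }\frac{m\omega^2}{D(\omega(\nu+in))}.$$
By Lemma 2(iii), this symbol is well defined on the disc when $k^2/\omega$ is small. Its ratio to $(\nu+in)^{-2}$ tends to $1$ as $k^2/\omega\to0$, uniformly in $n$, in $\xi$ and on the disc.

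Hence $qL_\nu\phi\to q_*L_\nu^0\phi$ in trace norm, uniformly on the disc, as $q\to q_*$ and $k^2/\omega\to0$. By Rouché's theorem, $\det(I+qL_\nu\phi)$ has a zero in the disc once $\epsilon_*$ is small. $\square$

**Proof of Theorem A(3) and of instability in Theorem C.** By Lemma 9, fix $q_*>0$ with $|\mathcal D(q_*)|>2$. Let $\epsilon_*$ be given by Lemma 10.

*Small amplitudes.* Choose $k\in k_1\mathbb N$ within distance $k_1$ of $q_*\bar\rho/(|\delta|A)$. Then $|\delta|A/m_k\to q_*$ as $A\to0$. So there is $A_1>0$ such that, for $A\le A_1$, the first condition in (18) holds and
$$\frac{k^2}{\omega}\le\frac{C}{A^2\omega}=\frac{C'}{B^2}.$$
The second condition therefore holds when $B\ge B_*$, for a suitable $B_*$ that does not depend on $\bar A$.

*Amplitudes in $[A_1,\bar A]$.* For each $A_0$ in this interval, Lemma 9 gives $k$ with $|\mathcal D(|\delta|A_0/m_k)|>2$. Apply Lemma 10 with this $k$ and with $q_*=|\delta|A_0/m_k$. It gives an exponent with positive real part for all $A$ near $A_0$ and all large $\omega$. By compactness, a single $\omega_0$ works on $[A_1,\bar A]$.

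In both cases Proposition 3 gives instability. This completes the proofs of Theorems A, B and C. $\square$
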